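# On the Optimal Regularity of Metrics with Bounded Curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** A metric with bounded curvature has log-Lipschitz first derivatives in suitable coordinates. It has been an open question whether other coordinates make them Lipschitz. We show that the answer is no, in every dimension $n\ge2$ and every signature, even when the curvature is continuous.

On surfaces we find the exact threshold. Put $\mu_*(r)=r\log(1/r)/\log\log(1/r)$. Every two-dimensional metric of bounded curvature has charts in which its first derivatives have modulus of continuity $O(\mu_*)$. Harmonic coordinates do not achieve this. In every dimension, a generic metric of bounded curvature has no chart, about any point, in which the modulus is $o(\mu_*)$.

The same modulus is optimal for the planar equation $\operatorname{div}v=f$ with $f$ bounded.

## 1. Introduction

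Let $\mathfrak M$ be a smooth manifold and let $g$ be a metric on it, of any signature, whose coefficients have Hölder continuous first derivatives. The Riemann tensor of $g$ is then a distribution. We say that $g$ has **bounded curvature** if this distribution is a locally bounded function.

Curvature involves two derivatives of $g$, so good coordinates should give two derivatives back. This is known short of the endpoint:

- *Riemannian metrics.* In harmonic coordinates $g\in W^{2,p}$ for all $p<\infty$, and $\partial g$ is log-Lipschitz [Nik83, Pet87, GW88, AKK+04]. This covers Alexandrov's manifolds with two-sided curvature bounds and the limits in the Cheeger–Gromov compactness theorem.
- *Arbitrary signature.* There are coordinates in which $g\in W^{2,p}$, $p<\infty$, even if $g$ is initially only Lipschitz [RT22].

The endpoint question arises in both settings (see [Pet87, KL21] and [RT20]): *is there always a chart in which $g$ is $C^{1,1}$?* We answer it in all dimensions, and on surfaces we determine the best regularity that a chart can give.

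Parts of our approach have counterparts in Yao's thesis on rough Frobenius-type theorems [Yao22], in particular its variant of Malgrange's method. Section 4.1 describes these and says what is taken from other work.

### 1.1 The Main Results

A **modulus** is a function $\mu$, defined for small $r>0$, with $\mu(r)\ge r$ and $\mu(r)\to0$ as $r\to0$. The two main examples are
$$\mu_{\log}(r):=r\log\frac1r,\qquad \mu_*(r):=r\,\frac{\log(1/r)}{\log\log(1/r)}.$$
Write $\operatorname{osc}_f(r):=\sup_{|x-y|\le r}|f(x)-f(y)|$. A function $f$ on an open subset of $\mathbb R^n$ is $C^\mu$ if every point has a neighborhood on which $\operatorname{osc}_f(r)=O(\mu(r))$ as $r\to0$. It is $C^{1,\mu}$ if it is $C^1$ with $C^\mu$ derivatives. The choice $\mu(r)=r$ gives $C^{1,1}$.

**Definition 0.** A metric $g$ is **$C^{1,\mu}$ in the chart $F$** if $F$ is a $C^1$-diffeomorphism from a nonempty open set $U\subseteq\mathfrak M$ onto an open subset of $\mathbb R^n$, and $g=F^*\tilde g$ on $U$ for a metric $\tilde g$ with $C^{1,\mu}$ coefficients.

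For Riemannian metrics nothing is lost by asking $F$ to be $C^1$, since a distance-preserving homeomorphism between Hölder continuous Riemannian metrics is a $C^1$-diffeomorphism [CH70, Tay06].

To speak of generic metrics, let $\mathfrak M$ be closed of dimension $n\ge2$. Fix $p\in(n,\infty)$ and a smooth connection $D$. For a symmetric 2-tensor $h$ put
$$(\operatorname{inc}h)_{ijkl}:=D_iD_kh_{jl}+D_jD_lh_{ik}-D_iD_lh_{jk}-D_jD_kh_{il}.\tag{1.1}$$
Let $\mathscr X$ be the Banach space of symmetric 2-tensors with $\|h\|_{W^{2,p}}+\|\operatorname{inc}h\|_{L^\infty}<\infty$. Let $\mathscr X_0$ be the closed subspace on which $\operatorname{inc}h$ is continuous.

In a smooth chart, replacing $D$ by $\partial$ in (1.1) changes only terms in $h$ and $\partial h$, which are Hölder continuous. The Riemann tensor of $g$ is $\pm\frac12\operatorname{inc}g$ plus a smooth function of $(x,g,\partial g)$. So the metrics in $\mathscr X$ (in $\mathscr X_0$) are exactly the $W^{2,p}$ metrics with bounded (continuous) curvature. They form an open set, on which the curvature depends continuously on $g$ in the $L^\infty$ norm.

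**Theorem 1 (Non-existence of $C^{1,1}$ charts).** *Let $\mathfrak M$ be a closed manifold of dimension $n\ge2$.*

1. *Outside a meagre subset of $\mathscr X$, no metric in $\mathscr X$ is $C^{1,\mu}$ in any chart, for any modulus $\mu=o(\mu_*)$.*
2. *Fix a modulus $\mu=o(\mu_*)$. Outside a meagre subset of $\mathscr X_0$, no metric in $\mathscr X_0$ is $C^{1,\mu}$ in any chart.*

*In particular, arbitrarily $C^1$-close to any smooth metric $g_0$ there is a metric whose curvature is continuous and uniformly close to that of $g_0$, and which is not $C^{1,1}$ in any chart about any point.*

*Remark.* Mollification in charts, with a partition of unity, is uniformly bounded on $\mathscr X$ and converges in $C^1$. Hence the Riemannian metrics of Theorem 1 are $C^1$-limits of smooth metrics with uniformly bounded curvature. They are Cheeger–Gromov limits.

On surfaces Theorem 1 is sharp.

**Theorem 2 (Sharp regularity on surfaces).** *Let $g$ be a metric of bounded curvature, of any signature, on a two-dimensional manifold. About every point there is a chart in which $g$ is $C^{1,\mu_*}$.*

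Harmonic and isothermal charts can fail to have this property; see Example 4.3. For $n\ge3$ we do not determine the optimal modulus exactly. It lies between $\mu_*$ and $\mu_{\log}$.

**Theorem 3 (Sharp regularity for the divergence equation).** *Every compactly supported $f\in L^\infty(\mathbb R^2)$ is the divergence of a $C^{\mu_*}$ vector field. There is such an $f$ that is not the divergence of a $C^\mu$ vector field near $0$, for any modulus $\mu=o(\mu_*)$.*

### 1.2 Notation and Organization

We write $A\lesssim B$, or $A=O(B)$, if $|A|\le CB$ for a constant $C$. Repeated tensor indices are summed. The symbol $\rho_r$ denotes $r^{-n}\rho(\cdot/r)$, where $\rho\ge0$ is a fixed smooth even function of integral one, supported in the unit ball.

We use $\mathscr C^s=B^s_{\infty\infty}(\mathbb R^n)$ for the Hölder–Zygmund spaces. For non-integer $s>0$ these are the Hölder spaces. The space $\mathscr C^1$ consists of the bounded continuous $f$ with $|f(x+y)+f(x-y)-2f(x)|\lesssim|y|$. Such functions are $C^{\mu_{\log}}$.

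For a symmetric matrix field $\gamma$ we write
$$\nabla\gamma:=(\partial_i\gamma_{jl}),\qquad(\operatorname{curl}\gamma)_{ijl}:=\partial_i\gamma_{jl}-\partial_j\gamma_{il}.$$
Hessians have zero curl. Let $\operatorname{Sym}$ denote the full symmetrization of a 3-tensor. The tensor $\nabla\gamma$ is symmetric in its last two indices, and exchanging its first two changes it by the curl. Hence
$$|\nabla\gamma-\operatorname{Sym}\nabla\gamma|\lesssim|\operatorname{curl}\gamma|.\tag{1.2}$$

We regard the Christoffel symbols as symmetric matrix fields $\Gamma^k=(\Gamma^k_{ij})$. The Riemann tensor is $\operatorname{curl}\Gamma^k$ plus terms quadratic in $\Gamma$. So $g$ has bounded curvature if and only if every $\operatorname{curl}\Gamma^k$ is locally bounded.

The paper is organized as follows:

- Section 2 collects three tools.
- Section 3 proves the linear form of Theorem 2 and shows how it produces a chart.
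- Section 4 discusses earlier work, proves the three theorems, and ends with examples and a problem.

## 2. The Tools

### 2.1 Moduli and paraproducts

On a ball, $\operatorname{osc}_f(kr)\le k\operatorname{osc}_f(r)$ for every integer $k\ge1$. Since $\mu(r)\ge r$, the $C^\mu$ functions form an algebra that contains the locally Lipschitz functions. This algebra is stable under precomposition with locally Lipschitz maps.

Let $\mathsf P_j$, $j\ge0$, be the inhomogeneous Littlewood–Paley blocks, with real kernels, and let $\mathsf S_j:=\sum_{k\le j}\mathsf P_k$. Put
$$\mathfrak P(f,h):=\sum_{j\ge3}\mathsf P_jf\cdot\mathsf S_{j-3}h,\qquad\mathfrak R(f,h):=\sum_{|j-k|\le2}\mathsf P_jf\cdot\mathsf P_kh.$$
Then $fh=\mathfrak P(f,h)+\mathfrak P(h,f)+\mathfrak R(f,h)$, and $\mathfrak P$ obeys the Leibniz rule.

**Lemma 2.1** ([BCD11, Sections 2.7 and 2.8]). *For $s>0$, the maps $\mathfrak P$ and $\mathfrak R$ are bounded from $\mathscr C^s\times L^\infty$ to $\mathscr C^s$. For every real $s$, the multiplier $\Delta^{-1}(1-\mathsf S_0)$ is bounded from $\mathscr C^s$ to $\mathscr C^{s+2}$.*

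### 2.2 Changes of chart

**Lemma 2.2.** *Let $g,\tilde g$ be $C^1$ metrics on open subsets of $\mathbb R^n$, and let $F$ be a $C^1$-diffeomorphism with $g=F^*\tilde g$. Then $F$ is $C^2$ and*
$$\Gamma^k_{ij}\,\partial_kF^a=\partial_i\partial_jF^a+(\tilde\Gamma^a_{bc}\circ F)\,\partial_iF^b\,\partial_jF^c.\tag{2.1}$$

This is classical for Riemannian metrics. The following proof covers every signature.

*Proof.* We work near $0$. With $J:=DF$ and $G:=\tilde g\circ F\in C^1$ we have $J^\top GJ=g$. For a small vector $h\ne0$ put
$$J_h:=J(\cdot+h),\qquad w:=\frac{F(\cdot+h)-F}{|h|},\qquad A:=\tfrac12G(J_h+J).$$
Since $F$, $g$ and $G$ are locally Lipschitz, we have, uniformly in $h$,
$$w=O(1),\qquad A^\top Dw+(Dw)^\top A=|h|^{-1}\big(J_h^\top GJ_h-J^\top GJ\big)=O(1).$$

Let $\varepsilon>0$. On a small ball, and for small $h$, the matrix $A$ is within $\varepsilon$ of the invertible matrix $A_0:=G(0)J(0)$. Let $\chi$ be a cutoff supported in this ball and equal to $1$ near $0$. Korn's inequality $\|D\zeta\|_{L^2}\le\|D\zeta+(D\zeta)^\top\|_{L^2}$, applied to $\zeta=\chi A_0^\top w\in C^1_c$, gives
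$$\|\chi Dw\|_{L^2}\le C_\chi+C\varepsilon\|\chi Dw\|_{L^2},$$
where $C$ depends only on $A_0$ and $n$. Taking $\varepsilon$ small, we get $F\in W^{2,2}$ near $0$.

We may now differentiate $J^\top GJ=g$ almost everywhere, and the usual permutation of indices gives (2.1). All its other terms are continuous, so $F\in C^2$. ∎

### 2.3 A uniform fundamental solution

For $a\in\mathbb C^2$ let $\partial_a:=a^1\partial_1+a^2\partial_2$ on $\mathbb R^2$. We need to invert $\partial_a$ locally on $L^\infty$, with a bound that survives when $a$ degenerates to a real vector.

**Lemma 2.3.** *For every $a\in\mathbb C^2$ there is a complex measure $\kappa_a$ on $\mathbb R^2$, of total variation at most an absolute constant, such that*
$$\partial_a\kappa_a=\nu_a:=\delta_0-\tfrac12\big(\delta_{\operatorname{Re}a}+\delta_{-\operatorname{Re}a}\big).$$

*Proof.* For $\zeta=s+it$ let
$$\kappa(\zeta):=\frac1{2\pi}\Big(\frac1\zeta-\frac1{2(\zeta-1)}-\frac1{2(\zeta+1)}\Big)=\frac1{2\pi\zeta(1-\zeta^2)}.$$
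Then $\kappa\in L^1(\mathbb C)$ and $(\partial_s+i\partial_t)\kappa=\delta_0-\frac12(\delta_1+\delta_{-1})$. Since $\kappa$ is integrable, this identity may be tested against any bounded smooth function with bounded gradient.

Let $\kappa_a$ be the pushforward of $\kappa\,ds\,dt$ under the linear map $T(s+it):=s\operatorname{Re}a+t\operatorname{Im}a$. For $\psi\in C_c^\infty(\mathbb R^2)$ we have $(\partial_s+i\partial_t)(\psi\circ T)=(\partial_a\psi)\circ T$. Testing against $\psi\circ T$ gives the result. ∎

## 3. A Variant of Malgrange's Method

By (2.1), a change of chart alters each $\Gamma^k$, to leading order, by a Hessian. The linear form of Theorem 2 is therefore the following.

**Theorem 3.1 (Improving a symmetric matrix field).** *Let $0<\alpha<1$. Let $\gamma\in\mathscr C^\alpha(\mathbb R^n)$ be a real symmetric matrix field with $\operatorname{curl}\gamma\in L^\infty$.*

1. *There is a real function $X\in\mathscr C^{2+\alpha}$ such that $\gamma-\nabla^2X\in\mathscr C^1$.*
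2. *If $n=2$, there is a real function $X\in\mathscr C^{2+\alpha}$ such that $\gamma-\nabla^2X$ is $C^{\mu_*}$.*

### 3.1 Overview of the estimate

We correct $\gamma$ in two stages. The first imposes an elliptic gauge. After it, each dyadic scale contributes $O(1)$ to $\nabla\gamma$, which gives the log-Lipschitz modulus.

For the second stage we group the scales into blocks, the $m$-th of which contains about $\log m$ dyadic scales. Given one direction in the space of 3-tensors, we can subtract a Hessian so that the whole block contributes $O(1)$ in that direction. The price is a contribution $O(\sqrt m)$ in the other directions.

At each location we choose the direction of the sum of the earlier contributions. The large part of the new contribution is then orthogonal to that sum. By Pythagoras' theorem the sum of $m$ blocks is $O(m)$, although these blocks cover about $m\log m$ dyadic scales.

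### 3.2 The elliptic gauge

*Proof of Theorem 3.1(1).* Let $X:=\Delta^{-1}(1-\mathsf S_0)\operatorname{tr}\gamma\in\mathscr C^{2+\alpha}$. By the symmetry of $\gamma$,
$$\Delta\gamma_{ij}-\partial_i\partial_j\operatorname{tr}\gamma=\partial_k(\partial_k\gamma_{ij}-\partial_i\gamma_{kj})+\partial_i(\partial_k\gamma_{jk}-\partial_j\gamma_{kk}).$$
The right side consists of first derivatives of bounded functions, so it lies in $\mathscr C^{-1}$. By Lemma 2.1,
$$\gamma-\nabla^2X=\mathsf S_0\gamma+\Delta^{-1}(1-\mathsf S_0)\big(\Delta\gamma-\nabla^2\operatorname{tr}\gamma\big)\in\mathscr C^1.\qquad∎$$

### 3.3 The one-block proposition

Let $n=2$. Fix a real $\chi\in C_c^\infty((-1,1)^2)$ with $\sum_{q\in\mathbb Z^2}\chi(\cdot-q)=1$. We write $\langle\sigma,\tau\rangle:=\sigma_{ijl}\tau_{ijl}$ for the bilinear pairing of 3-tensors, and $\gamma(b,c):=\gamma_{jl}b^jc^l$.

**Proposition 3.2.** *Let $N\ge1$, and let $\gamma$ be a smooth real symmetric matrix field on $\mathbb R^2$ with*
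$$|\operatorname{curl}\gamma|\le1,\qquad|\nabla^k\gamma|\le N^k\quad(0\le k\le4).$$
*For every real symmetric 3-tensor $\sigma$ there is a real function $X\in C_c^\infty((-1,1)^2)$ such that*
$$|\nabla^kX|\lesssim N^k\quad(0\le k\le4),\qquad\big|\langle\sigma,\chi\nabla\gamma-\nabla^3X\rangle\big|\lesssim|\sigma|.$$
*The constants depend only on $\chi$.*

*Proof.* If $\sigma=0$, take $X=0$. Otherwise, the binary cubic form $\sigma_{ijl}\xi_i\xi_j\xi_l$ splits into linear factors over $\mathbb C$. That is,
$$\sigma=\lambda\operatorname{Sym}(a\otimes b\otimes c),\qquad a,b,c\in\mathbb C^2\setminus\{0\}.$$
Multiplying $a,b,c$ by complex scalars, we arrange that
$$|a|=1,\qquad|\operatorname{Im}b|\le|\operatorname{Re}b|=10,\qquad|\operatorname{Im}c|\le|\operatorname{Re}c|=20.$$
These triples form a compact set, and a product of nonzero linear forms is nonzero. Hence $|\lambda|\lesssim|\sigma|$.

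Fix $\tilde\chi\in C_c^\infty(B(0,3))$ equal to $1$ on $B(0,2)$, and put $\tilde\gamma:=\tilde\chi\gamma$. Since $|\gamma|\le1$, we have $\operatorname{curl}\tilde\gamma=O(1)$. By (1.2),
$$\partial_a\tilde\gamma(b,c)=\partial_b\tilde\gamma(a,c)+O(1)=\partial_c\tilde\gamma(a,b)+O(1).\tag{3.1}$$

With the measures of Lemma 2.3, define
$$Z:=\kappa_b*\kappa_c*\tilde\gamma(b,c).$$
The measures $\kappa_b,\kappa_c,\nu_b,\nu_c$ have bounded total variation. Therefore $|\nabla^kZ|\lesssim N^k$ for $k\le4$, and $Z$, $\partial_bZ$, $\partial_cZ$, $\partial_b\partial_cZ$ are $O(1)$. By (3.1) we also have
$$\begin{aligned}
\partial_aZ&=\nu_b*\kappa_c*\tilde\gamma(a,c)+O(1)=O(1),\\
\partial_a\partial_cZ&=\nu_b*\nu_c*\tilde\gamma(a,c)+O(1)=O(1),\\
\partial_a\partial_bZ&=\nu_b*\nu_c*\tilde\gamma(a,b)+O(1)=O(1).
\end{aligned}$$

The measure $\nu_b*\nu_c-\delta_0$ is supported in $\{|x|\ge10\}$. Hence $\partial_b\partial_cZ=\gamma(b,c)$ on $B(0,2)$, which contains the support of $\chi$. The Leibniz rule and the seven $O(1)$ bounds above give
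$$\partial_a\partial_b\partial_c(\chi Z)=\chi\,\partial_a\gamma(b,c)+O(1).$$
Multiplying by $\lambda$ and using (1.2), we get
$$\langle\sigma,\nabla^3(\chi Z)\rangle=\langle\sigma,\chi\nabla\gamma\rangle+O(|\sigma|).$$
Since $\sigma$ and $\gamma$ are real, $X:=\operatorname{Re}(\chi Z)$ has the required properties. ∎

### 3.4 The iteration

*Proof of Theorem 3.1(2).* By part (1) and homogeneity we may assume $\|\gamma\|_{\mathscr C^1}+\|\operatorname{curl}\gamma\|_{L^\infty}\le1$. All norms below are supremum norms.

*Step 1: the blocks.* For $m\ge1$ let
$$N_m:=2m^{1/6},\qquad r_1:=1,\qquad r_{m+1}:=r_m/N_m,\qquad\gamma_m:=\rho_{r_{m+1}}*\gamma-\rho_{r_m}*\gamma.$$
Since $\rho$ is even and $\gamma\in\mathscr C^1$, we have $\|\gamma-\rho_r*\gamma\|\lesssim r$. In particular $\gamma=\rho*\gamma+\sum_m\gamma_m$. The identity
$$\gamma_m=\rho_{r_{m+1}}*(\gamma-\rho_{r_m}*\gamma)-\rho_{r_m}*(\gamma-\rho_{r_{m+1}}*\gamma)$$
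gives the first of the following bounds, and the second is immediate:
$$\|\nabla^k\gamma_m\|\lesssim r_m^{1-k}N_m^k\quad(0\le k\le4),\qquad\|\operatorname{curl}\gamma_m\|\le2.\tag{3.2}$$

*Step 2: the corrections.* We define functions $X_m$ recursively, together with
$$E_m:=\gamma_m-\nabla^2X_m,\qquad H_m:=\operatorname{Sym}\nabla(E_1+\dots+E_m),\qquad H_0:=0.$$
Suppose $H_{m-1}$ is known. For $q\in\mathbb Z^2$ let $\gamma_{m,q}(y):=r_m^{-1}\gamma_m(r_m(q+y))$. By (3.2), this field satisfies the hypotheses of Proposition 3.2 with $N=N_m$, up to an absolute constant factor. Let $X_{m,q}$ be the function which the proposition provides for
$$\sigma=H_{m-1}(r_mq),$$
and put
$$X_m(x):=r_m^3\sum_{q\in\mathbb Z^2}X_{m,q}(x/r_m-q).$$
The $q$-th term is supported in the square $Q_{m,q}:=r_m(q+(-1,1)^2)$, and each point lies in at most four of these squares. Therefore
$$\|X_m\|_{C^2}\lesssim r_mN_m^2,\qquad\|\nabla^kE_m\|\lesssim r_m^{1-k}N_m^{k+2}\quad(k=0,1,2).\tag{3.3}$$

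Moreover $H_m=H_{m-1}+\sum_qI_{m,q}$, where
$$I_{m,q}(x):=\operatorname{Sym}\big(\chi\nabla\gamma_{m,q}-\nabla^3X_{m,q}\big)(x/r_m-q)$$
is supported in $Q_{m,q}$ and satisfies
$$|I_{m,q}|\lesssim N_m^3,\qquad|\langle H_{m-1}(r_mq),I_{m,q}\rangle|\lesssim\|H_{m-1}\|.\tag{3.4}$$

*Step 3: linear growth.* By (3.3), and since $2\le N_j\le N_m$ for $j<m$,
$$\|\nabla H_{m-1}\|\lesssim\sum_{j<m}\frac{N_j^4}{r_j}=\sum_{j<m}\frac{N_j^3}{r_{j+1}}\le\frac{2N_m^3}{r_m}.$$
Thus $|H_{m-1}(x)-H_{m-1}(r_mq)|\lesssim N_m^3$ for $x\in Q_{m,q}$. Now expand
$$|H_m|^2=|H_{m-1}|^2+2\sum_q\langle H_{m-1}(r_mq),I_{m,q}\rangle+2\sum_q\langle H_{m-1}-H_{m-1}(r_mq),I_{m,q}\rangle+\Big|\sum_qI_{m,q}\Big|^2.$$
By (3.4) and $N_m^6=64m$, there is an absolute constant $K\ge1$ with
$$\|H_m\|^2\le\|H_{m-1}\|^2+K\|H_{m-1}\|+Km.$$
Since $(m-1)^2+(m-1)+m=m^2$, induction gives $\|H_m\|\le Km$.

The curl of $E_1+\dots+E_m$ is $(\rho_{r_{m+1}}-\rho)*\operatorname{curl}\gamma$, which is bounded by $2$. So (1.2) gives
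$$\|\nabla(E_1+\dots+E_m)\|\lesssim m.\tag{3.5}$$

*Step 4: the modulus.* For $j\ge3$ we have $r_jN_j^2\lesssim r_jN_{j-1}N_{j-2}=r_{j-2}$. By (3.3), $X:=\sum X_m$ converges in $C^2$ and $E:=\sum E_m$ converges uniformly. They satisfy
$$\gamma-\nabla^2X=\rho*\gamma+E.$$

Let $r_{m+1}<r\le r_m$. By (3.5) and (3.3),
$$\operatorname{osc}_E(r)\le r\,\Big\|\nabla\sum_{j\le m+2}E_j\Big\|+2\sum_{j\ge m+3}\|E_j\|\lesssim mr+r_{m+1}\lesssim mr.$$
Put $L:=\log(1/r)$ and let $r$ be small. From $r\le r_m\le((m-1)!)^{-1/6}$ we get $m\log m\lesssim L$. Either $m\le\sqrt L$ or $\log m\ge\frac12\log L$, and in both cases $m\lesssim L/\log L$. Hence $\operatorname{osc}_E(r)\lesssim\mu_*(r)$.

As $\rho*\gamma$ is Lipschitz, $\gamma-\nabla^2X$ is $C^{\mu_*}$. Finally $\nabla^2X=\gamma-\rho*\gamma-E\in\mathscr C^\alpha$, so $X\in\mathscr C^{2+\alpha}$. ∎

### 3.5 From Hessians to charts

The obvious chart $x+X(x)$ leaves the error $\nabla X\cdot\nabla^2X$, which is as rough as $\nabla^2X$. A paraproduct removes it.

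**Proposition 3.3.** *Let $0<\alpha<1$ and let $\mu$ be a modulus. Let $\Gamma^1,\dots,\Gamma^n$ be symmetric matrix fields on $\mathbb R^n$. Suppose that each $\Gamma^k-\nabla^2X^k$ is $C^\mu$, for some real $X^k\in\mathscr C^{2+\alpha}$. Then there is a $C^2$-diffeomorphism $F$ of $\mathbb R^n$ such that all the functions $\partial_i\partial_jF^a-\Gamma^k_{ij}\partial_kF^a$ are $C^\mu$.*

*Proof.* Replacing $X^k$ by $X^k-\mathsf S_lX^k$ changes $\Gamma^k-\nabla^2X^k$ by a smooth field. Taking $l$ large, we may assume that $\|X\|_{\mathscr C^2}$ is as small as we wish.

By Lemma 2.1 and the contraction principle, the equation
$$Y^a=\mathfrak P\big(X^k,\delta^a_k+\partial_kY^a\big)$$
has a solution $Y\in\mathscr C^2$ with $\|\nabla Y\|_{L^\infty}\le\frac12$. The equation and Lemma 2.1 then give $Y\in\mathscr C^{2+\alpha}$. So $F(x):=x+Y(x)$ is a $C^2$-diffeomorphism, and $J^a_k:=\partial_kF^a\in\mathscr C^{1+\alpha}$.

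Differentiating the equation twice, we obtain
$$\partial_i\partial_jF^a=\mathfrak P(\partial_i\partial_jX^k,J^a_k)+\mathfrak P(\partial_jX^k,\partial_iJ^a_k)+\partial_i\mathfrak P(X^k,\partial_jJ^a_k).$$
The last two terms lie in $\mathscr C^{1+\alpha}$, because $\nabla J$ is bounded. The first term equals
$$J^a_k\,\partial_i\partial_jX^k-\mathfrak P(J^a_k,\partial_i\partial_jX^k)-\mathfrak R(J^a_k,\partial_i\partial_jX^k),$$
and here the last two terms lie in $\mathscr C^{1+\alpha}$, because $\nabla^2X$ is bounded. Hence $\partial_i\partial_jF^a-\Gamma^k_{ij}J^a_k$ differs by a Lipschitz function from $(\partial_i\partial_jX^k-\Gamma^k_{ij})J^a_k$, which is $C^\mu$. ∎

## 4. The Theorems and the Proofs

### 4.1 Historical remarks and ideas of the proof

DeTurck and Kazdan [DK81] showed that harmonic coordinates are optimal on the Hölder scale. They need not give $C^{1,1}$ for a metric of bounded curvature [Pet87], but this left open whether other coordinates do. Reintjes and Temple [RT20] met the same question for shock waves in general relativity. They restated it as the existence of a Lipschitz tensor whose difference from the connection is flat. That splitting appears in the proof of Lemma 4.2.

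Some of our steps parallel [Yao22], whose paraproduct notation we use. In Section 4.2 there, which is joint work with Street [SY22], the regularity of $d\lambda$ for a coframe $\lambda$ is turned into better coordinates. This is done by imposing an elliptic gauge, as Malgrange did, and paraproducts control the effect of the rough change of variables. The thesis also measures log-Lipschitz regularity by the growth of the gradients of smooth truncations. Its Theorem 7 turns the failure of a constant-coefficient endpoint estimate into the non-existence of a chart.

We apply similar ideas to a connection and its curvature. The new ingredient is the second, non-elliptic gauge of Sections 3.3 and 3.4. Choosing each frequency block in terms of the lower ones goes back to Bourgain and Brezis [BB03]. Keeping a sum short by making each step nearly orthogonal to it is the device of Blackwell's approachability theorem [Bla56].

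On the negative side, Preiss [Pre97] and McMullen [McM98] proved that some bounded functions are not divergences of Lipschitz fields. This is dual to a case of Ornstein's non-inequality [Orn62], and it is the phenomenon behind Theorem 1 for $\mu(r)=r$. The test functions of Lemma 4.1 are an explicit form of the laminates of Conti, Faraco and Maggi [CFM05]. Kazaniecki and Wojciechowski [KW24] used Riesz products to quantify Ornstein's theorem by a power of the logarithm smaller than one.

In related recent work, Cheng [Che26] uses bounded densities with no good Jacobian representation to build metrics of bounded curvature that have no isometric immersion of bounded mean curvature.

### 4.2 The good charts: proof of Theorem 2

Work in a smooth chart about the given point, and multiply the Christoffel symbols by a cutoff equal to $1$ near that point. This gives $\Gamma^1,\Gamma^2\in\mathscr C^\alpha(\mathbb R^2)$ with bounded curl, for some $\alpha\in(0,1)$.

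By Theorem 3.1(2), Proposition 3.3 applies with $\mu=\mu_*$. Let $F$ be the resulting $C^2$-diffeomorphism. Near the image of the point, $\tilde g:=(F^{-1})^*g$ is $C^1$, and by (2.1) its Christoffel symbols are $C^{\mu_*}$. Since
$$\partial_c\tilde g_{ab}=\tilde g_{db}\tilde\Gamma^d_{ca}+\tilde g_{ad}\tilde\Gamma^d_{cb},$$
the metric $\tilde g$ is $C^{1,\mu_*}$. ∎

*Remark.* With Theorem 3.1(1) in place of Theorem 3.1(2), the same proof gives $C^{1,\mu_{\log}}$ charts in every dimension and signature.

### 4.3 The test functions

In the rest of the paper $m$ runs over the positive even integers, and $\delta_m:=(2m)^{-m}$. The squares $Q_m:=[2^{-m},2^{1-m}]\times[0,2^{-m}]$ are disjoint, lie in the unit disc, and shrink to the origin.

**Lemma 4.1.** *There are step functions $\phi_m$, supported in $Q_m$, such that $\int\phi_m=0$, $\frac12\le\|\phi_m\|_{L^1}\le1$, and*
$$\Big|\int v\cdot\nabla\phi_m\Big|\lesssim\frac{\operatorname{osc}_v(\delta_m)}{\mu_*(\delta_m)}\tag{4.1}$$
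*for every continuous vector field $v$ on $\mathbb R^2$. Here $\nabla\phi_m$ is a measure, and the constant is absolute.*

*Proof.* We first work on the unit square. Let $\varepsilon$ be the 1-periodic function equal to $1$ on $[0,\frac12)$ and to $-1$ on $[\frac12,1)$. For $1\le j\le m$ let $\varepsilon_j(x):=\varepsilon(m^jx^1)$ if $j$ is odd, and $\varepsilon_j(x):=\varepsilon(m^jx^2)$ if $j$ is even. Define
$$\pi_0:=\mathbf 1_{[0,1)^2},\qquad d_j:=\varepsilon_j\pi_{j-1},\qquad\pi_j:=\pi_{j-1}+d_j,$$
$$\psi':=\sum_{j\text{ odd}}d_j,\qquad\psi'':=\sum_{j\text{ even}}d_j,\qquad\psi:=\psi'-\psi''.$$

Since $m$ is even, $\varepsilon_1,\dots,\varepsilon_{j-1}$ are constant on the squares of the grid of mesh $m^{-j}$, and $\varepsilon_j$ has mean zero on each of them. So the $\varepsilon_j$ are independent symmetric signs on $[0,1)^2$. It follows that $\pi_j\ge0$, $\|\pi_j\|_{L^1}=\|d_j\|_{L^1}=1$ and $\int d_j=0$.

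If a function $f$ is constant on the squares of a grid of mesh $s$, the measure $\partial_if$ has total variation at most $2\|f\|_{L^1}/s$. With $s=\frac12m^{-j}$ this gives
$$\|\partial_i\pi_j\|_{TV}\le4m^j,\qquad\|\partial_id_j\|_{TV}\le4m^j,\qquad\|\partial_i\psi\|_{TV}\le8m^m.\tag{4.2}$$

*The size of $\psi$.* Consider the set where $\varepsilon_1=\dots=\varepsilon_{j-1}=1$ and $\varepsilon_j=-1$. It has measure $2^{-j}$. On it, $d_i=2^{i-1}$ for $i<j$, $d_j=-2^{j-1}$, and $d_i=0$ for $i>j$. Hence
$$(-1)^j\psi=2^{j-1}+\sum_{i<j}(-1)^{j-1-i}2^{i-1}\ge2^{j-1}$$
there. These $m$ sets are disjoint, so $m/2\le\|\psi\|_{L^1}\le m$.

*Smooth vector fields.* For smooth $v$ we have
$$\int\psi\operatorname{div}v=\int(\psi'+\psi'')(\partial_1v_1-\partial_2v_2)+2\int\psi'\,\partial_2v_2-2\int\psi''\,\partial_1v_1.$$
The first integral is $O(\|\nabla v\|_{L^\infty})$, because $\psi'+\psi''=\pi_m-\pi_0$.

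For odd $j$ let $D_j:=m^{-j}\operatorname{dist}(m^jx^1,\mathbb Z)\,\pi_{j-1}$. The jumps of $\pi_{j-1}$ in $x^1$ occur where $m^jx^1\in\mathbb Z$, so $\partial_1D_j=d_j$. By (4.2), $\|\partial_2D_j\|_{TV}\le2/m$. Integrating by parts twice,
$$\Big|\int d_j\,\partial_2v_2\Big|=\Big|\int\partial_1v_2\;\partial_2D_j\Big|\le\frac2m\|\nabla v\|_{L^\infty}.$$
Exchanging the variables gives the same bound for $\int d_j\,\partial_1v_1$ when $j$ is even. Summing over $j$, we get
$$\Big|\int v\cdot\nabla\psi\Big|\lesssim\|\nabla v\|_{L^\infty}.\tag{4.3}$$

*Continuous vector fields.* Let $s:=m^{-m}$. We have $\|\nabla(\rho_s*v)\|_{L^\infty}\lesssim\operatorname{osc}_v(s)/s$ and $\|v-\rho_s*v\|_{L^\infty}\le\operatorname{osc}_v(s)$. Applying (4.3) to $\rho_s*v$ and (4.2) to the remainder gives
$$\Big|\int v\cdot\nabla\psi\Big|\lesssim\operatorname{osc}_v(s)/s.$$

Finally put $\phi_m(x):=m^{-1}4^m\psi(2^mx-(1,0))$. By scaling, $|\int v\cdot\nabla\phi_m|\lesssim\operatorname{osc}_v(\delta_m)/(m\delta_m)$. This implies (4.1), since
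$$\frac{\mu_*(\delta_m)}{\delta_m}=\frac{m\log(2m)}{\log(m\log(2m))}\le2m.\qquad∎$$

### 4.4 The obstruction: proof of Theorem 1

In a smooth chart $x=(x',y)\in\mathbb R^2\times\mathbb R^{n-2}$, put
$$W(h):=\partial_1^2h_{22}-2\partial_1\partial_2h_{12}+\partial_2^2h_{11}.$$
This is the component $1212$ of (1.1) with $D=\partial$.

**Lemma 4.2.** *Let $0<\alpha<1$ and let $\mu=O(\mu_*)$ be a modulus. Let $g\in\mathscr C^{1+\alpha}_{\mathrm{loc}}(U)$ be a metric that is $C^{1,\mu}$ in a chart $F$ defined on $U$. Then on $U$,*
$$W(g)=\partial_1v_1+\partial_2v_2+b,$$
*where $v_1,v_2$ are $C^\mu$ and $b\in\mathscr C^\alpha_{\mathrm{loc}}$.*

*Proof.* By Lemma 2.2, $F$ is $C^2$ and satisfies (2.1). Both $\Gamma$ and $\tilde\Gamma$ are locally $\mathscr C^\alpha$, so $F\in\mathscr C^{2+\alpha}_{\mathrm{loc}}$.

Let $\beta_i:=g_{2k}\Gamma^k_{i1}$ for $i=1,2$. Explicitly, $\beta_1=\partial_1g_{12}-\frac12\partial_2g_{11}$ and $\beta_2=\frac12\partial_1g_{22}$. Hence $W(g)=2(\partial_1\beta_2-\partial_2\beta_1)$.

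Put $P_a:=g_{2k}((DF)^{-1})^k_a$ and $V^a:=\partial_1F^a$. Both are locally $\mathscr C^{1+\alpha}$. By (2.1),
$$\beta_i=P_a\,\partial_iV^a+G_i,\qquad G_i:=P_a(\tilde\Gamma^a_{bc}\circ F)\,\partial_iF^b\,V^c,$$
and $G_i$ is $C^\mu$. For $C^1$ functions, approximation by smooth ones gives the distributional identity
$$\partial_1(P_a\partial_2V^a)-\partial_2(P_a\partial_1V^a)=\partial_1P_a\,\partial_2V^a-\partial_2P_a\,\partial_1V^a.$$
Let $b$ be twice the right side, and let $(v_1,v_2):=(2G_2,-2G_1)$. ∎

*Proof of Theorem 1.* Let $\alpha:=1-n/p$, so that the elements of $\mathscr X$ are $\mathscr C^{1+\alpha}$. Choose countably many smooth charts $x=(x',y)$, each containing the closure of the box $B:=\{|x'|<1,\ |y|<1\}$, so that every nonempty open subset of $\mathfrak M$ contains the domain of one of them.

Fix $\eta\in C_c^\infty(\{|y|<1\})$ with integral one; when $n=2$ we omit $y$ and $\eta$. For each chosen chart define linear functionals
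$$\ell_m(h):=\int W(h)(x',y)\,\phi_m(x')\,\eta(y)\,dx'\,dy.$$
They are bounded on $\mathscr X$, uniformly in $m$.

*Step 1: a good chart makes $\ell_m$ small.* Suppose that a metric $g\in\mathscr X$ is $C^{1,\mu}$ in some chart $F$, with $\mu=o(\mu_*)$. Take a chosen chart inside the domain of $F$, and apply Lemma 4.2. Since $W(g)$ is bounded and $v$ is continuous, we may test the identity against $\phi_m\otimes\eta$, by mollifying $\phi_m$ and passing to the limit. This gives
$$\ell_m(g)=\int\Big(-\int v(\cdot,y)\cdot\nabla\phi_m+\int b(\cdot,y)\,\phi_m\Big)\eta(y)\,dy.$$
We cut $v$ off outside $\overline B$ and apply (4.1) to the first term. For the second we use $\int\phi_m=0$ and $\operatorname{diam}Q_m\lesssim2^{-m}$. For all large $m$ we obtain
$$|\ell_m(g)|\le C_g\,\theta_m,\qquad\theta_m:=\frac{\mu(\delta_m)}{\mu_*(\delta_m)}+2^{-\alpha m}\longrightarrow0.\tag{4.4}$$

*Step 2: the functionals are not small.* Let $f\in L^\infty(\mathbb R^2)$ vanish outside the unit disc, and let $u$ be its Newtonian potential. Then $\Delta u=f$, and the Calderón–Zygmund estimate bounds $u$ locally in $W^{2,p}$ by a multiple of $\|f\|_{L^\infty}$.

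Consider the tensor $h_0:=u(x')\big((dx^1)^2+(dx^2)^2\big)$. With $D=\partial$, every component of $\operatorname{inc}h_0$ equals $0$ or $\pm f(x')$. Multiply $h_0$ by a fixed cutoff that is supported in the chart and equals $1$ on $B$. Apart from cutting off these components, this adds to (1.1) only terms in $u$ and $\nabla u$. We obtain $h_f\in\mathscr X$ with
$$\|h_f\|_{\mathscr X}\lesssim\|f\|_{L^\infty},\qquad\ell_m(h_f)=\int f\phi_m.\tag{4.5}$$
If $f$ is continuous, then $h_f\in\mathscr X_0$.

*Step 3: part (1).* Since the $\ell_m$ are uniformly bounded, $\{h\in\mathscr X:\ell_m(h)\to0\}$ is a closed subspace. For
$$f_*:=\sum_m\operatorname{sgn}\phi_m$$
we have $\ell_m(h_{f_*})=\|\phi_m\|_{L^1}\ge\frac12$. So the subspace is proper, and hence nowhere dense. The union of these subspaces over the chosen charts is meagre. By (4.4) it contains every metric that is $C^{1,\mu}$ in some chart for some $\mu=o(\mu_*)$.

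*Step 4: part (2).* Taking the supremum in (4.5) over continuous $f$ with $|f|\le1$, we see that the norms of the $\ell_m$ on $\mathscr X_0$ are bounded below. For the fixed modulus $\mu$, the norms of $\ell_m/\theta_m$ therefore tend to infinity. By the Banach–Steinhaus theorem, $\{h\in\mathscr X_0:\ell_m(h)=O(\theta_m)\}$ is meagre. We take the union over the chosen charts and use (4.4) again.

The last assertion of the theorem follows from part (2) with $\mu(r)=r$, since the complement of a meagre subset of $\mathscr X_0$ is dense. ∎

### 4.5 The divergence equation: proof of Theorem 3

Let $u$ be the Newtonian potential of $f$, and let
$$\gamma:=\begin{pmatrix}\partial_1u&\partial_2u\\\partial_2u&-\partial_1u\end{pmatrix}\in\mathscr C^{1/2}(\mathbb R^2).$$
Then $\partial_1\gamma_{21}-\partial_2\gamma_{11}=0$ and $\partial_1\gamma_{22}-\partial_2\gamma_{12}=-f$. By Theorem 3.1(2) there is a $C^{\mu_*}$ field $E=\gamma-\nabla^2X$, which has the same curl. Hence $v:=(-E_{22},E_{12})$ satisfies $\operatorname{div}v=f$.

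For the second assertion, suppose that $f_*=\operatorname{div}v$ near $0$, where $v$ is $C^\mu$. After cutting $v$ off, (4.1) gives for all large $m$
$$\tfrac12\le\int f_*\phi_m=-\int v\cdot\nabla\phi_m\lesssim\frac{\mu(\delta_m)}{\mu_*(\delta_m)}.$$
So $\mu$ is not $o(\mu_*)$. ∎

### 4.6 Examples and a problem

**Example 4.3 (Harmonic charts are not optimal).** Near $0\in\mathbb R^2$ let $g=e^{2u}|dx|^2$, where $u=\big((x^1)^2-(x^2)^2\big)\log|x|$. Then $|\Delta u|\le4$, so $g$ has bounded curvature. But $\partial_1u(t,0)=2t\log|t|+t$, so $g$ is not $C^{1,\mu_*}$ in these coordinates.

The $g$-harmonic functions are the Euclidean harmonic functions. Every harmonic chart is therefore a smooth function of $x$, and $g$ is not $C^{1,\mu_*}$ in any harmonic chart about $0$. The chart of Theorem 2 is strictly better than all of them.

**Example 4.4 (Static dust).** Let $g$ be a metric on $S^2$, close to the round one, that lies outside the meagre set constructed in Step 4 above for $\mu(r)=r$. Its Gauss curvature $K$ is continuous and positive. The Lorentzian metric $-dt^2+g$ has Einstein tensor $K\,dt^2$, so it solves the Einstein equations in $2+1$ dimensions for dust of density $K$.

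In the coordinates $(x^1,x^2,t)$ this metric has the same quantity $W$ as $g$. By (4.4) it is not $C^{1,1}$ in any chart. We make no claim about shock wave solutions in $3+1$ dimensions.

The proof of Theorem 2 needs $n=2$ in order to factor a cubic form into linear forms.

**Problem 4.5.** Does Theorem 2 hold for $n\ge3$? If not, which modulus between $\mu_*$ and $\mu_{\log}$ is optimal?
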